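# The optimal rate in the almost splitting theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider an $\mathsf{RCD}(-(N-1)\delta,N)$ space and a point $p$ whose excess, with respect to two points at distance at least $L$, is at most $\varepsilon$. Put $\eta=\sqrt\delta+L^{-1}+\varepsilon$. We prove that the unit ball at $p$ is close to a ball in a product $\mathbb R\times X'$, in distance and in measure, with error $O(\eta^{1/(N-1)})$ for $N>4$ and $O(\eta^{2/(N+2)})$ for $2<N<4$. For $N=4$ the error is $\eta^{1/3}$ up to a logarithm. These exponents are optimal for every $N>3$, and for integer $N\ge4$ they are optimal already among smooth manifolds with nonnegative Ricci curvature.

## 1. Introduction

### 1.1 Historical background and statement of the results

Cheeger and Gromoll [CG] proved that a complete manifold with nonnegative Ricci curvature which contains a line is a product. Cheeger and Colding [CC] showed that this rigidity is stable: a long, almost minimizing curve forces the balls near its middle to be Gromov–Hausdorff close to balls in a product $\mathbb R\times X'$, with $X'$ a geodesic space.

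Gigli [G1, Theorem 1.4] extended the splitting theorem to $\mathsf{RCD}(0,N)$ spaces, that is, to infinitesimally Hilbertian $\mathsf{CD}(0,N)$ spaces. He also gave an equivalent almost splitting formulation [G1, Theorem 1.5], in the following setting:

$$
\begin{aligned}
&(X,\mathsf d,\mathfrak m)\text{ is }\mathsf{RCD}(-(N-1)\delta,N),\quad \operatorname{supp}\mathfrak m=X,\quad \mathfrak m(B_1(p))=1,\\
&\mathsf d(p,q_\pm)\ge L,\qquad \mathsf d(p,q_+)+\mathsf d(p,q_-)-\mathsf d(q_+,q_-)\le\varepsilon,\\
&\eta:=\sqrt\delta+L^{-1}+\varepsilon\le \tfrac12 .
\end{aligned}\tag{1.1}
$$

His theorem says that the distance from $B_1(p)$ to a product ball tends to $0$ with $\eta$. It is obtained by compactness and gives no rate. The closest quantitative results we know are the following.

- Abresch and Gromoll [AG] bounded the excess pointwise. At unit scale their bound is of order $L^{-1/(N-1)}$.
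- The smooth proof in [CC] is effective, and Xu [X] worked it out with explicit constants.
- Colding and Naber [CN] obtained sharp $L^2$ Hessian bounds for the heat regularization of a distance function. Mondino and Naber [MN] and Deng [D] developed such estimates on $\mathsf{RCD}$ spaces.
- Cheeger, Jiang and Naber [CJN] proved sharp Hessian bounds for splitting functions on noncollapsed manifolds.

The sharp estimates in this list concern functions. To our knowledge the optimal rate for the distance was unknown even for smooth manifolds. Put

$$
\Theta_N(\eta):=\begin{cases}\eta^{1/(N-1)},&N>4,\\ \eta^{1/3}|\log\eta|^{7/3},&N=4,\\ \eta^{2/(N+2)},&2<N<4.\end{cases}
$$

Products always carry the distance $\sqrt{|t-s|^2+\mathsf d'^2}$.

**Theorem 1.1 (Almost splitting with a rate).** *Let $N>2$ and assume (1.1). There are a compact geodesic space $(X',\mathsf d')$, a point $x'\in X'$, a finite measure $\mathfrak m'$ on $X'$, and a Borel map $f:B_2(p)\to\mathbb R\times X'$ with $f(p)=(0,x')$, such that the following hold with $B':=B_1((0,x'))$ and $C=C(N)$.*

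*i) The map $f$ changes distances by at most $C\Theta_N(\eta)$.*

*ii) Every point of $B'$ is within $C\Theta_N(\eta)$ of $f(B_1(p))$.*

*iii) For every $1$-Lipschitz function $\zeta$ vanishing outside $B'$,*
$$\Big|\int_{B_2(p)}\zeta\circ f\,d\mathfrak m-\int\zeta\,d(\mathcal L^1\times\mathfrak m')\Big|\le C\Theta_N(\eta).$$

*In particular, $\mathsf d_{GH}(B_1(p),B')\le C\Theta_N(\eta)$.*

**Theorem 1.2 (Optimality).** *Let $N>3$. For every large $L$ there is a space as in (1.1), with $\delta=\varepsilon=0$, such that*
$$\mathsf d_{GH}\big(B_1(p),B_1((0,x'))\big)\ge c(N)\,L^{-\min\{\frac1{N-1},\frac2{N+2}\}}$$
*for every pointed metric space $(X',x')$. If $N\ge4$ is an integer, $X$ can be taken to be $\mathbb R^N$ with a complete smooth metric of nonnegative Ricci curvature.*

Other radii follow by scaling, and spaces with $N\le2$ are covered by increasing $N$. No noncollapsing assumption is made. Three questions remain open here.

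- We do not know whether the logarithm is needed for $N=4$.
- We do not claim optimality for $N\le3$.
- As in [CC], our factor $X'$ is only a geodesic space. In [G1] the factor is $\mathsf{RCD}(0,N-1)$, and we have no rate under that additional requirement.

### 1.2 Where the exponents come from

This subsection is informal and is not used later.

The hypotheses produce a function $h$ with $|\nabla h|\approx1$ and $\int|\operatorname{Hess}h|^2\lesssim\eta$. We want its gradient flow to preserve distances up to an error $\theta$. The Hessian is controlled only on average, so a geodesic must be replaced by a thick family of curves.

At distance $r$ from its endpoints, a geodesic can be displaced by $R=\sqrt{\theta r}$ at a cost of only $\theta$ in length. Under the flow, the displaced pieces at this scale sweep a region of volume at least $rR^{N-2}$. Their length therefore changes by about $r(\eta/rR^{N-2})^{1/2}$. This is at most $\theta$ exactly when
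$$\eta r^3\le R^{N+2}.$$
For $r=\theta$ the condition reads $\eta\le\theta^{N-1}$, and for $r=1$ it reads $\eta\le\theta^{(N+2)/2}$. The first is the stronger condition for $N>4$, and the second for $N<4$.

### 1.3 Structure of the paper and conventions

Section 2 constructs $h$, following the parabolic approximation of [CN]. Section 3 estimates the flow on pairs of small sets. It refines the segment inequality of [CC] and uses a stopping argument of the kind found in [CN, KW]. Section 4 joins these estimates along a random polygon and obtains a Pythagorean formula. Section 5 proves Theorem 1.1, and Section 6 proves Theorem 1.2.

The overall plan of building the product from a gradient flow is that of [CC, G1]. The new ingredients are the counting argument in Proposition 3.2, the polygon in Proposition 4.2, and the examples.

The symbols $\lesssim$, $\approx$, $O(\cdot)$ and $C$ involve constants depending only on $N$. In Sections 2–5 we assume (1.1) with $N>2$, and put $\mathcal B:=B_{10^6}(p)$. The ball $2\mathcal B$ has twice this radius. Section 5 uses points of $B_{30}(p)$, and each earlier result is invoked for points, radii and times in a fixed bounded range. All flow lines and geodesics involved then stay in $\mathcal B$, and we leave these bounds implicit.

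## 2. The regularized distance is almost affine

### 2.1 Preliminary notions

We use the following known facts.

**Volume.** For $x\in\mathcal B$ and $r\lesssim1$ we have $\mathfrak m(B_r(x))\gtrsim r^N$, and $\mathfrak m$ is locally doubling [S]. For $u$ supported in $2\mathcal B$ we have the Sobolev inequality $\|u\|^2_{L^{2N/(N-2)}}\lesssim\int(|\nabla u|^2+u^2)\,d\mathfrak m$; see [R, HK].

**Laplacian comparison** [G2]. With $\mathsf d_y:=\mathsf d(y,\cdot)$, we have $\Delta(\mathsf d_y^2/2)\le N+(N-1)\sqrt\delta\,\mathsf d_y$ as measures.

**Heat flow** [JLZ, Da, AGS]. For $t\lesssim1$ the kernel of the heat semigroup $P_t$ satisfies
$$
p_t(x,y)\gtrsim\frac{e^{-\mathsf d^2(x,y)/3t}}{\mathfrak m(B_{\sqrt t}(x))},\qquad
(p_t+t|\partial_tp_t|)(x,y)\lesssim\frac{e^{-\mathsf d^2(x,y)/5t}}{\mathfrak m(B_{\sqrt t}(x))}.\tag{2.1}
$$
For Lipschitz $u$ we have everywhere $\operatorname{lip}(P_tu)^2\le e^{2(N-1)\delta t}P_t|\nabla u|^2$. By (2.1), upper bounds on the Laplacian of a function of polynomial growth can be integrated along the heat flow. In particular
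$$P_t\mathsf d_y^2(x)\le\mathsf d^2(x,y)+Ct\qquad\text{for }x,y\in\mathcal B,\ t\lesssim1.\tag{2.2}$$

**Second order calculus** [G3, MN]. There is a Lipschitz cut-off $\chi:X\to[0,1]$, equal to $1$ on $\mathcal B$ and supported in $2\mathcal B$, with $|\nabla\chi|+|\Delta\chi|\lesssim1$. If $h$ is Lipschitz and $\Delta h$ is locally Lipschitz, then $h$ is locally in $H^{2,2}$, $\ d|\nabla h|^2=2\operatorname{Hess}h(\nabla h,\cdot)$, and
$$\tfrac12\Delta|\nabla h|^2\ge|\operatorname{Hess}h|^2+\langle\nabla h,\nabla\Delta h\rangle-(N-1)\delta|\nabla h|^2 .$$

### 2.2 Result

**Proposition 2.1 (The splitting function).** *There is a $1$-Lipschitz function $h$, with locally Lipschitz Laplacian and $h(p)=0$, such that $w:=1-|\nabla h|^2$ and $V:=|\operatorname{Hess}h|$ satisfy*
$$\sup_{2\mathcal B}|\Delta h|\lesssim\eta,\qquad\int_{\mathcal B}V^2\,d\mathfrak m\lesssim\eta,\qquad\|w\|_{L^{(N-1)/(N-2)}(\mathcal B)}\lesssim\eta.$$

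*Proof.* **Construction.** Put $\ell:=1/(2\eta)\le L/2$. Let $\vartheta(r)=r$ for $r\ge\ell$ and $\vartheta(r)=(r^2+\ell^2)/(2\ell)$ for $r\le\ell$. The functions $b_\pm:=\vartheta(\mathsf d_{q_\pm})-\mathsf d(p,q_\pm)$ are $1$-Lipschitz and vanish at $p$.

Since $\vartheta$ is a concave function of $r^2/2$ with derivative $1/\max\{\ell,r\}$, Laplacian comparison gives $\Delta b_\pm\le C\eta$ on $X$. Hence
$$P_tb_\pm\le b_\pm+C\eta t,\qquad \Delta P_1b_\pm\le C\eta.$$
The function $e:=b_++b_-+\varepsilon$ is nonnegative, and $P_2e(p)\lesssim\eta$. By (2.1), $|\Delta P_1e|\lesssim P_2e(p)\lesssim\eta$ on $2\mathcal B$. Thus $\Delta P_1b_+=\Delta P_1e-\Delta P_1b_-\ge-C\eta$ there. So
$$h:=e^{-(N-1)\delta}\big(P_1b_+-P_1b_+(p)\big)$$
is $1$-Lipschitz and satisfies the first estimate.

**The gradient.** Let $\sigma$ be a unit speed geodesic from $p$ to $q_+$. Then $P_2b_+(\sigma_1)\le-1+C\eta$, while $P_2b_+(p)\ge-\varepsilon-P_2b_-(p)\ge-C\eta$. Therefore
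$$1-C\eta\le P_1h(p)-P_1h(\sigma_1)\le e^{(N-1)\delta}\int_0^1\sqrt{1-P_1w(\sigma_s)}\,ds .$$
It follows that $P_1w(\sigma_s)\lesssim\eta$ for some $s$. By (2.1), $\int_{2\mathcal B}w\,d\mathfrak m\lesssim\eta$.

**The Hessian.** For bounded nonnegative $\varphi\in W^{1,2}$ supported in $2\mathcal B$, the Bochner inequality gives
$$\int\varphi V^2\le\frac12\int\langle\nabla\varphi,\nabla w\rangle+C\eta\int(\eta\varphi+|\nabla\varphi|).\tag{2.3}$$
Take $\varphi=\chi$ and integrate the first term on the right by parts. This yields $\int_{\mathcal B}V^2\lesssim\eta$.

**Higher integrability.** For $\eta\le\lambda\le1$ put $w_\lambda:=\min\{w,\lambda\}$ and $\varphi:=\chi^2(\lambda-w_\lambda)$. Then
$$\langle\nabla\varphi,\nabla w\rangle=-\chi^2|\nabla w_\lambda|^2+\big\langle\nabla\chi^2,\nabla(\lambda w_\lambda-w_\lambda^2/2)\big\rangle,$$
and $0\le\lambda w_\lambda-w_\lambda^2/2\le\lambda w$. So (2.3) and Young's inequality give $\int\chi^2|\nabla w_\lambda|^2\lesssim\lambda\eta$. Also $\int_{2\mathcal B}w_\lambda^2\lesssim\lambda\eta$. The Sobolev inequality for $\chi w_\lambda$ now gives
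$$\mathfrak m(\mathcal B\cap\{w>\lambda\})\lesssim(\eta/\lambda)^{N/(N-2)}.$$
Since $\frac{N-1}{N-2}<\frac N{N-2}$, the last estimate follows. ∎

## 3. The flow almost preserves horizontal distances on average

### 3.1 Preliminary notions

**The flow.** The field $\chi\nabla h$ has a regular Lagrangian flow $(\Phi_t)_{t\in\mathbb R}$ [AT]. Almost every trajectory is $1$-Lipschitz, $\Phi_s\circ\Phi_t=\Phi_{s+t}$ a.e., and $(\Phi_t)_\sharp\mathfrak m\le e^{C|t|}\mathfrak m$. For trajectories in $\mathcal B$,
$$\tfrac d{dt}h(\Phi_tz)=1-w(\Phi_tz).\tag{3.1}$$
Along such trajectories, the density of $(\Phi_t)_\sharp\mathfrak m$ at $\Phi_tz$ equals $\exp(-\int_0^t\Delta h(\Phi_sz)\,ds)=1+O(\eta)$; see [BDS].

For almost every pair of trajectories, the derivative of their distance is given by the usual first variation formula [D, Section 3].

**Geodesics.** Fix $x$. For a.e. $y$ there is a unique geodesic $\gamma:[0,1]\to X$ from $x$ to $y$ [GRS]. For $s\ge1/2$, the map $y\mapsto\gamma_s$ sends $\mathfrak m|_{\mathcal B}$ to a measure bounded by $C\mathfrak m$. This is the measure contraction property [S].

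Put $\gamma'_s:=s^{-1}\nabla(\mathsf d_x^2/2)(\gamma_s)$. The differentiation formulas of Gigli and Tamanini [GT] give, for a.e. $y$,
$$(h\circ\gamma)'=\langle\nabla h,\gamma'\rangle,\qquad (h\circ\gamma)''=\operatorname{Hess}h(\gamma',\gamma'),\qquad(w\circ\gamma)'=-2\operatorname{Hess}h(\nabla h,\gamma').$$
Here $(h\circ\gamma)'$ and $w\circ\gamma$ are locally absolutely continuous on $(0,1]$ and take the expected values at $s=1$. Exchanging $x$ and $y$ treats the endpoint $s=0$. Compare [D, Section 3].

### 3.2 Result

For a pair $(x,y)$ write
$$D:=\mathsf d(x,y),\qquad H:=h(y)-h(x),\qquad F(x,y):=D^2-H^2\ge0.$$
In a product, $F$ is the squared distance in the factor. Along the geodesic $\gamma$ from $x$ to $y$ put
$$v(s):=(h\circ\gamma)'(s)-H+\tfrac H2w(\gamma_s),\qquad M:=\sup|v|,$$
$$S^2:=\int_0^1V(\gamma_s)^2\,ds,\qquad W:=\int_0^1w(\gamma_s)\,ds.$$

**Lemma 3.1 (First variation of $F$).** *For a.e. pair $(x,y)$ we have*
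$$\langle\nabla h,\nabla_xF\rangle=-2v(0)-Hw(x),\qquad\langle\nabla h,\nabla_yF\rangle=2v(1)+Hw(y),\tag{3.2}$$
$$\int_0^1v\,ds=\frac{HW}2,\qquad|v'|\le D\,V(\gamma)\sqrt{F-2Hv},\qquad M\le\frac{DW}2+2D^2S,\tag{3.3}$$
$$|h(\gamma_s)-h(x)-sH|\le2M.\tag{3.4}$$

*Proof.* Identities (3.2) and the value of $\int v$ follow from the definitions. For $E:=\gamma'-H\nabla h$ we have
$$v'=\operatorname{Hess}h(E,\gamma'),\qquad |E|^2=F-2Hv,\qquad |E|\le2D.$$
This gives the rest of (3.3). For (3.4), integrate $(h\circ\gamma)'-H=v-\frac H2w\circ\gamma$ and use $|H|W/2\le M$. ∎

The factor $\sqrt{F-2Hv}$ is small for geodesics almost parallel to the flow. It will compensate for the fact that such geodesics sweep little volume.

**Proposition 3.2 (Two small sets).** *Let $x,y\in X$, $R>0$, $r:=\mathsf d(x,y)+R$, and let $a,b\in\mathbb R$ satisfy $|b-a|\le r/2$. Let $\mu,\nu$ be measures of mass at most $1$, concentrated on $B_R(x)$ and $B_R(y)$. Assume $\mu,\nu\le\Lambda\mathfrak m$ with $\Lambda\ge R^{-N}$, and put*
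$$\kappa:=(\Lambda\eta r^3)^{1/2}/R.$$
*Then, outside a set of pairs $(z,z')$ of $\mu\times\nu$-measure $\lesssim\kappa$,*
$$
\begin{gathered}
|F(\Phi_az,\Phi_bz')-F(z,z')|\le R^2,\\
|h(\Phi_az)-h(z)-a|\le R^2/r,\qquad|h(\Phi_bz')-h(z')-b|\le R^2/r.
\end{gathered}\tag{3.5}
$$

*Proof.* We may assume $\kappa\le1$.

**Step 1: stopping.** Join $(0,0)$ to $(a,b)$ by a path $(a(t),b(t))$ with two phases. In the first, $a(t)=0$ and $b(t)$ moves at unit speed from $0$ to $b-a$. In the second, both move at unit speed and their difference is constant.

Put $x_t:=\Phi_{a(t)}z$ and $y_t:=\Phi_{b(t)}z'$. Call the pair *alive* at time $t$ if (3.5) holds with $(a(t'),b(t'))$ in place of $(a,b)$ for all $t'\le t$. Write
$$[\![U]\!]:=\iint\mathbf 1_{\rm alive}\,U\,dt\,d(\mu\times\nu).$$
Below, $D,H,F,v,M,S,W$ and $\gamma$ refer to $(x_t,y_t)$. If a pair dies, one of the three quantities in (3.5) has varied by its full threshold during the life of the pair. By (3.1) and Markov's inequality it is therefore enough to prove
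$$[\![w(y_t)+|a'(t)|w(x_t)]\!]\lesssim\kappa R^2/r,\qquad\big[\!\!\big[\,|\tfrac d{dt}F|\,\big]\!\!\big]\lesssim\kappa R^2.\tag{3.6}$$

**Step 2: position of the living geodesics.** Put
$$F_0:=F(x,y),\qquad H_t:=h(y)-h(x)+b(t)-a(t),\qquad D_t:=\sqrt{F_0+H_t^2}.$$
For a living pair, $F=F_0+O(rR)$ and $H=H_t+O(R)$. Hence $D^2=D_t^2+O(rR)$.

Moreover $|D_t-\mathsf d(x,y)|\le r/2$. So $D\lesssim r$, and either $R\ge r/4$ or $D_t\ge r/4$. In both cases $D=D_t+O(R)$. The point $\xi=\gamma_s$ thus satisfies
$$
\begin{gathered}
\mathsf d(x_t,\xi)=sD_t+O(R),\qquad\mathsf d(y_t,\xi)=(1-s)D_t+O(R),\\
h(\xi)=h(x)+a(t)+O(r).
\end{gathered}\tag{3.7}
$$
If in addition $M\le R$, then (3.4) gives
$$h(\xi)=h(x)+a(t)+sH_t+O(R).\tag{3.8}$$

For $s\ge1/2$ we freeze $z$ and integrate in $z'$. By the measure contraction property, the distribution of $\gamma_s$ has density $\lesssim\Lambda$. For $s\le1/2$ we freeze $z'$ instead.

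Let $\Sigma(\xi)$ be the set of $(s,t)$ for which $\xi$ can occur, given the frozen variable. Fubini's theorem gives, for $U\ge0$ and any weight $\varpi(s,t)$,
$$\Big[\!\!\Big[\int_0^1\varpi^2U(\gamma_s)\,ds\Big]\!\!\Big]\lesssim\Lambda\Big(\sup\iint_{\Sigma(\xi)}\varpi^2\,ds\,dt\Big)\int_{\mathcal B}U\,d\mathfrak m.\tag{3.9}$$
The supremum is over $\xi$ and the frozen variable. The same estimate holds when the left side is restricted to $\{M\le R\}$, and then (3.8) may be included in the definition of $\Sigma(\xi)$.

**Step 3: a first count.** By (3.7), for each $t$ the admissible $s$ form a set of measure $\lesssim R/r$. The admissible $t$ form a set of measure $\lesssim r$: the first phase lasts at most $r$, and in the second we use the last relation in (3.7). Hence $|\Sigma(\xi)|\lesssim R$.

The measure $U\mapsto[\![\int_0^1U(\gamma_s)ds]\!]$ therefore has mass $\lesssim1$ and density $\lesssim\Lambda R$. So do $U\mapsto[\![U(y_t)]\!]$ and $U\mapsto[\![|a'|U(x_t)]\!]$. Indeed, the value of $h$ at a moving endpoint determines $t$ up to $O(R)$ in each phase.

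Proposition 2.1, Hölder's inequality and $\Lambda\ge R^{-N}$ now give
$$[\![S^2]\!]\lesssim\Lambda R\eta,$$
$$[\![W+w(y_t)+|a'|w(x_t)]\!]\lesssim\eta(\Lambda R)^{\frac{N-2}{N-1}}\le\Lambda R^2\eta=\frac{\kappa^2R^4}{r^3}\le\frac{\kappa R^2}r.\tag{3.10}$$
This proves the first estimate in (3.6).

If $M>R$, then (3.3) implies $M\lesssim rW+r^4S^2/R$. Consequently
$$[\![M\mathbf 1_{M>R}]\!]\lesssim\kappa R^2+r^4\Lambda\eta\lesssim\kappa R^2.\tag{3.11}$$

**Step 4: a finer count when $M\le R$.** Let $\varpi=s$ in the first phase and $\varpi=1$ in the second. Put $F_*:=F_0+rR$. We claim that
$$\iint_{\Sigma(\xi)}\varpi^2\,ds\,dt\lesssim rR^2/F_*.\tag{3.12}$$
If $F_0\le4rR$, this follows from $|\Sigma(\xi)|\lesssim R$. Otherwise $R<r/4$, $D_t\approx r$ and $F_*\approx F_0$.

In the first phase $x_t=z\in B_R(x)$. So (3.7) and (3.8) give $F(x,\xi)=s^2F_0+O(rR)$, which confines $s^2$ to an interval of length $\lesssim rR/F_0$. For each $s$, (3.8) confines $t$ to an interval of length $\lesssim R/s$. The integral is thus $\lesssim R\int s\,ds\lesssim rR^2/F_0$.

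In the second phase $c:=H_t/D_t$ is constant, and $1-|c|\ge F_0/(2D_t^2)\gtrsim F_0/r^2$. If $z$ is frozen, (3.7) and (3.8) give
$$a(t)+c\,\mathsf d(x_t,\xi)=h(\xi)-h(x)+O(R).$$
The left side is monotone in $t$, with speed at least $1-|c|$. So $t$ lies in an interval of length $\lesssim Rr^2/F_0$. If $z'$ is frozen, use $a(t)-c\,\mathsf d(y_t,\xi)$ in the same way. Multiplying by the bound $R/r$ for the range of $s$ proves (3.12).

**Step 5: conclusion.** Suppose $M\le R$. Then (3.3) gives $|v'|\lesssim r\sqrt{F_*}\,V(\gamma)$. We have $v(1)=\int v+\int sv'$ and $v(0)=\int v-\int(1-s)v'$, and only $v(1)$ enters in the first phase. By (3.2), for all living pairs,
$$|\tfrac d{dt}F|\lesssim r\big(W+w(y_t)+|a'|w(x_t)\big)+M\mathbf 1_{M>R}+\mathbf 1_{M\le R}\,r\sqrt{F_*}\int_0^1\varpi V(\gamma_s)\,ds .$$
The first two terms are controlled by (3.10) and (3.11). By Cauchy–Schwarz, (3.9) and (3.12), the last contributes at most
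$$Cr\sqrt{F_*}\,\big(\Lambda\eta\,rR^2/F_*\big)^{1/2}=C\kappa R^2.$$
This proves (3.6). ∎

## 4. The Pythagorean formula holds up to the optimal error

### 4.1 Preliminary notions

Let $\epsilon_0=\epsilon_0(N)>0$ be small, to be fixed in the proofs. The implicit constants do not depend on it. Define $\theta$ by
$$\eta=\epsilon_0\theta^{N-1}\ \ (N>4),\qquad\eta|\log\eta|^7=\epsilon_0\theta^3\ \ (N=4),\qquad\eta=\epsilon_0\theta^{(N+2)/2}\ \ (N<4).$$
Then $\theta$ is a constant multiple of $\Theta_N(\eta)$. We may assume that $\eta$ and $\theta$ are as small as we wish, because otherwise Theorem 1.1 holds with $X'$ a point and $\mathfrak m'=0$. In all cases $\eta\le\epsilon_0\theta^{N-1}$.

For $\theta\le r\lesssim1$ put
$$\omega(r):=(\theta/r)^\beta+r^\beta,\quad\beta:=\frac{|N-4|}{2(N+3)},\qquad\text{if }N\ne4,$$
and $\omega(r):=\theta/r+|\log\eta|^{-1}$ if $N=4$. Then $\omega(\theta)\approx1$ and $\omega(2r)\approx\omega(r)$. Direct substitution gives
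$$\sum_{\theta\le2^j\theta\lesssim1}\omega(2^j\theta)\lesssim1,\qquad\eta r^3\le\epsilon_0(\theta r)^{(N+2)/2}\omega(r)^{N+3}.\tag{4.1}$$

### 4.2 Result

Individual trajectories may behave badly, but most of a small ball moves together.

**Lemma 4.1 (The coarse flow).** *There are points $\Psi_tx$, defined for every $x$ and $t$ in our range, with the following properties.*

*i) Let $R\ge\theta$ and $A\ge1$. If $\mu\le AR^{-N}\mathfrak m$ has mass at most $1$ and is concentrated on $B_R(x)$, then*
$$\mu\{z:\mathsf d(\Phi_tz,\Psi_tx)>CR\}\lesssim(A\eta R^{1-N})^{1/2}\le\sqrt{A\epsilon_0}.$$

*ii) $\mathsf d(\Psi_tx,x)\le|t|+\theta$ and $|h(\Psi_tx)-h(x)-t|\le2\theta$.*

*iii) $\mathsf d(\Psi_tx,\Psi_ty)\lesssim\mathsf d(x,y)+\theta$ and $\mathsf d(\Psi_s\Psi_tx,\Psi_{s+t}x)\lesssim\theta$.*

*Proof.* Let $\mu_R\lesssim R^{-N}\mathfrak m$ be the normalized restriction of $\mathfrak m$ to $B_R(x)$. Apply Proposition 3.2 with $y=x$ and $a=b=t$. A pair satisfying (3.5) has $\mathsf d(\Phi_tz,\Phi_tz')\le5R$.

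By Fubini's theorem, for $R=2^j\theta$ and $\epsilon_0$ small, there is a point $c_j\in\Phi_t(B_R(x))$ with
$$\mathsf d(c_j,x)\le|t|+R,\qquad|h(c_j)-h(x)-t|\le2R,\qquad\mu_R\{\mathsf d(\Phi_t\cdot,c_j)>5R\}\le\tfrac14.$$
For $\mu$ as in i), Proposition 3.2 applied to $\mu\times\mu_R$ then yields
$$\mu\{\mathsf d(\Phi_t\cdot,c_j)>10R\}\lesssim(A\eta R^{1-N})^{1/2}.$$
The choice $\mu=\mu_{R/2}$ shows that $\mathsf d(c_{j-1},c_j)\le13R$. Hence $\Psi_tx:=c_0$ is within $26R$ of $c_j$. This gives i), after rounding $R$ up to a dyadic multiple of $\theta$, and it gives ii).

For the first claim in iii), take $R=\mathsf d(x,y)+\theta$. Apply i) to $\mu_R$ at $x$ with radius $R$, and at $y$ with radius $2R$.

For the second, restrict $\mu_\theta$ to $\{\mathsf d(\Phi_t\cdot,\Psi_tx)\le5\theta\}$ and push it forward by $\Phi_t$. Apply i) to this measure at $\Psi_tx$ with time $s$, and to $\mu_\theta$ at $x$ with time $s+t$. In each argument some point satisfies both conclusions. ∎

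In particular $\mathsf d(\Psi_sx,\Psi_tx)\le|s-t|+C\theta$. We will also use that moving $x$ and $y$ by $O(\theta)$ changes $F(x,y)$ by $O(\theta(\mathsf d(x,y)+\theta))$.

**Proposition 4.2 (One-sided estimate).** *Put $d:=\mathsf d(x,y)$. If $|b-a|\le d/2$, then*
$$F(\Psi_ax,\Psi_by)\le F(x,y)+C\theta(d+\theta).$$

*Proof.* For $d\le4\theta$ this follows from Lemma 4.1. Otherwise choose $k$ with $\theta\le2^{-k}d<2\theta$.

**The random polygon.** Let $0=s_0<s_1<\dots<s_{2k}=1$ be the numbers
$$0,\ 2^{-k},\ 2^{1-k},\ \dots,\ \tfrac12,\ \dots,\ 1-2^{1-k},\ 1-2^{-k},\ 1,$$
and put $\ell_i:=s_{i+1}-s_i$. For $0<i<2k$ put
$$r_i:=d\min\{s_i,1-s_i\},\qquad\omega_i:=\omega(r_i),\qquad\tau_i:=\theta r_i\omega_i^2,\qquad R_i^2:=A\theta r_i\omega_i,$$
where $A=A(N)$ is large. Note that $\ell_{i-1}d\approx\ell_id\approx r_i$.

Fix a geodesic $\sigma:[0,1]\to X$ from $x$ to $y$. Put $z_0:=x$ and $z_{2k}:=y$. Choose the other $z_i$ independently, with laws $p_{\tau_i}(\sigma_{s_i},\cdot)\mathfrak m$.

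By (2.2) and Chebyshev's inequality, $z_i\notin B_{R_i}(\sigma_{s_i})$ has probability $\lesssim\omega_i/A$. By (4.1) we can fix $A$ so that these probabilities add up to at most $1/10$.

The random variable $\sum_i\mathsf d^2(z_i,z_{i+1})/\ell_i-d^2$ is nonnegative, by Cauchy–Schwarz. Applying (2.2) in each variable shows that its mean is $\lesssim d\sum_i\tau_i/r_i\lesssim\theta d$. Thus, with probability at least $9/10$,
$$\sum_i\frac{\mathsf d^2(z_i,z_{i+1})}{\ell_i}\le d^2+C\theta d.\tag{4.2}$$

**Moving the polygon.** Put $t_i:=a+s_i(b-a)$. Let $\tilde z_i:=\Phi_{t_i}z_i$ for $0<i<2k$, and let $\tilde z_0:=\Psi_ax$ and $\tilde z_{2k}:=\Psi_by$.

For an interior edge, apply Proposition 3.2 to the laws of $z_i$ and $z_{i+1}$, restricted to their balls, with times $t_i,t_{i+1}$. Here $R\approx R_i$, $r\approx r_i$ and $\Lambda\approx\tau_i^{-N/2}$. By (4.1),
$$\kappa^2\lesssim\frac{\eta r_i^3}{(\theta r_i)^{(N+2)/2}\,\omega_i^{N+1}}\le\epsilon_0\omega_i^2.$$
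The failure probabilities therefore add up to $O(\sqrt{\epsilon_0})$. When (3.5) holds, we have
$$\mathsf d^2(\tilde z_i,\tilde z_{i+1})\le\mathsf d^2(z_i,z_{i+1})+2\ell_i(b-a)\big(h(z_{i+1})-h(z_i)\big)+\ell_i^2(b-a)^2+CR_i^2.\tag{4.3}$$

For the first edge, $r_1\approx R_1\approx\sqrt{\tau_1}\approx\theta$. Lemma 4.1 gives $\mathsf d(\tilde z_0,\tilde z_1)\lesssim\theta$ outside an event of probability $O(\sqrt{\epsilon_0})$. So (4.3) holds with error $C\theta^2$, because every term is $O(\theta^2)$. The last edge is treated in the same way.

For small $\epsilon_0$, some polygon has all these properties. Divide (4.3) by $\ell_i$, sum over $i$, and use (4.2) and $\sum R_i^2/r_i\lesssim\theta$. We obtain
$$\mathsf d^2(\Psi_ax,\Psi_by)\le d^2+2(b-a)(h(y)-h(x))+(b-a)^2+C\theta d.$$
The claim now follows from Lemma 4.1 ii). ∎

Define $\pi(x):=\Psi_{-h(x)}x$. By Lemma 4.1,
$$|h(\pi x)|\lesssim\theta,\qquad\mathsf d(\pi\Psi_tx,\pi x)\lesssim\theta,\qquad\mathsf d(\pi x,x)\le|h(x)|+\theta.\tag{4.4}$$

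**Theorem 4.3 (Pythagorean formula).** *For all $x,y\in B_{30}(p)$,*
$$\Big|\mathsf d(x,y)-\sqrt{(h(x)-h(y))^2+\mathsf d^2(\pi x,\pi y)}\Big|\lesssim\theta.$$

*Proof.* Put $d:=\mathsf d(x,y)$. Apply Proposition 4.2 to $(x,y)$ with times $(t,t)$, and to $(\Psi_tx,\Psi_ty)$ with times $(-t,-t)$. With Lemma 4.1 iii) this gives
$$|F(\Psi_tx,\Psi_ty)-F(x,y)|\lesssim\theta(d+\theta).\tag{4.5}$$

Next we claim that
$$|F(x,\Psi_sy)-F(x,y)|\lesssim\theta(d+\theta)\qquad\text{if }|s|\le(d+\theta)/4.$$
For $d\le7\theta$ both terms are $O(\theta^2)$. For $d>7\theta$ we have both $|s|\le d/2$ and $|s|\le\mathsf d(x,\Psi_sy)/2$. So Proposition 4.2 applies in both directions.

Now let $t>0$; negative $t$ is analogous. Put $t_0:=0$, $d_j:=\mathsf d(x,\Psi_{t_j}y)$ and $t_{j+1}:=\min\{t,\,t_j+(d_j+\theta)/4\}$. By the claim and Lemma 4.1 iii), the $j$-th step changes $F(x,\Psi_{t_j}y)$ by $O(\theta(d_j+\theta))$. This is $O(\theta(t_{j+1}-t_j))$ for every step but the last. Summing,
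$$|F(x,\Psi_ty)-F(x,y)|\lesssim\theta(d+|t|+\theta).\tag{4.6}$$

Use (4.5) with $t=-h(x)$. Then use (4.6) for the resulting pair, with $t=h(x)-h(y)$, which has modulus at most $d$. We get $F(\pi x,\pi y)=F(x,y)+O(\theta(d+\theta))$. By (4.4) this says
$$d^2=(h(x)-h(y))^2+\mathsf d^2(\pi x,\pi y)+O(\theta(d+\theta)),$$
which implies the theorem. ∎

## 5. The distance and the measure almost split

### 5.1 Preliminary notions

We use two elementary facts. A finite metric space $\Gamma$ embeds isometrically in $\ell^\infty(\Gamma)$. Also, a curve $c$ in $\ell^\infty(\Gamma)$ with $\|c(s)-c(t)\|\le|s-t|+\lambda$ is within $\lambda$ of a $1$-Lipschitz curve. Indeed, one can replace each coordinate $c_j(s)$ by $\inf_t(c_j(t)+|s-t|)$.

### 5.2 Result

*Proof of Theorem 1.1.* **The factor.** Partition $B_{30}(p)$ into finitely many Borel sets of diameter at most $\theta$. On each set, let $\hat\pi$ be the value of $\pi$ at one chosen point. By Theorem 4.3, $\mathsf d(\hat\pi x,\pi x)\lesssim\theta$ and $\mathsf d(\hat\pi x,\hat\pi y)\le\mathsf d(x,y)+C\theta$.

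Let $\Gamma\subset X$ be the finite image of $\hat\pi$, and put $x':=\hat\pi(p)$. In $\ell^\infty(\Gamma)$, consider the union of the closed cubes of radius $A\theta$ about the points of $\Gamma$, with $A=A(N)$ large. Let $X'$ be the component of this union containing $x'$, with its length distance $\mathsf d'$. It is compact and geodesic, and $\mathsf d'\ge\mathsf d$ on $\Gamma\cap X'$.

Let $x,y\in B_{10}(p)$. A geodesic of $X$ from $\hat\pi x$ to $\hat\pi y$ lies in $B_{30}(p)$. Its image under $\hat\pi$ is within $C\theta$ of a $1$-Lipschitz curve in $\ell^\infty(\Gamma)$. By (4.4), the endpoints of that curve are within $C\theta$ of $\hat\pi x$ and $\hat\pi y$.

For $A$ large the curve lies in the union of the cubes. Hence $\hat\pi(B_{10}(p))\subset X'$, and
$$\mathsf d'(\hat\pi x,\hat\pi y)=\mathsf d(\hat\pi x,\hat\pi y)+O(\theta).$$
Thus $f:=(h,\hat\pi)$ satisfies i) on $B_{10}(p)$, by Theorem 4.3.

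**Almost surjectivity.** Let $(t,u)\in B'$, and choose $g\in\Gamma$ whose cube contains $u$. The point $z:=\Psi_tg$ lies in $B_3(p)$. By (4.4), $h(z)=t+O(\theta)$ and $\mathsf d(\hat\pi z,g)\le C\theta$, with $C$ independent of $A$. For $A$ large, $\hat\pi z$ lies in the same cube as $u$, so $f(z)$ is within $O(\theta)$ of $(t,u)$.

By i), $\mathsf d(z,p)\le1+O(\theta)$. Moving $z$ along a geodesic towards $p$ proves ii). Since $\mathbb R\times X'$ is geodesic, i) and ii) give the Gromov–Hausdorff bound.

**The measure.** For $z\in B_5(p)$ and $|t|\le2$, let $\mathrm{err}_t(z)$ be the distance between $f(\Phi_tz)$ and $(h(z)+t,\hat\pi z)$. If $R\ge\theta$, $z\in B_R(x)$ and $\mathsf d(\Phi_tz,\Psi_tx)\le CR$, then $\mathrm{err}_t(z)\lesssim R$.

Cover $B_5(p)$ by balls of radius $R$ with bounded overlap. Lemma 4.1 i) gives
$$\mathfrak m\{\mathrm{err}_t>CR\}\lesssim(\eta R^{1-N})^{1/2}\qquad\text{for }\theta\le R\le1.$$
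Since $\mathrm{err}_t\lesssim1$, we obtain
$$\int_{B_5(p)}\mathrm{err}_t\,d\mathfrak m\lesssim\theta+\eta^{1/2}\int_\theta^1R^{(1-N)/2}\,dR\lesssim\theta.\tag{5.1}$$
The last step uses $\eta\le\theta^{N-1}$ when $N>3$, and $\eta\le\theta^{(N+2)/2}$ when $2<N\le3$.

Put $\varphi(s):=(1-|s|)_+$ and $\mathfrak m':=\hat\pi_\sharp\big(\varphi(h)\,\mathfrak m|_{B_5(p)}\big)$. If $\zeta$ is as in iii), then $\zeta\circ f$ vanishes outside $B_2(p)$ and wherever $|h|\ge1$. We change variables by $\Phi_{-t}$, whose Jacobian is $1+O(\eta)$, and then use (5.1):
$$
\begin{aligned}
\int\zeta\circ f\,d\mathfrak m&=\int_{-2}^2\!\int\varphi(h+t)\,\zeta\circ f\,d\mathfrak m\,dt\\
&=\int_{-2}^2\!\int_{B_5(p)}\varphi(h(z))\,\zeta(h(z)-t,\hat\pi z)\,d\mathfrak m(z)\,dt+O(\theta)\\
&=\int\zeta\,d(\mathcal L^1\times\mathfrak m')+O(\theta).
\end{aligned}
$$
This is iii). ∎

## 6. The exponents cannot be improved

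The notation of this section is independent of the previous ones. In both examples the cross-section changes slightly with a coordinate $t$, and a superharmonic coefficient of $dt^2$ restores nonnegative curvature. Related constructions appear in [KaW, CN].

### 6.1 Preliminary notions

**Lemma 6.1 (An obstruction to being a product).** *Suppose that $\mathsf d_{GH}(B_1(p),B_1((0,x')))<\vartheta$, with $\vartheta$ small. For each $z\in B_{1/2}(p)$ there are $z^\pm\in B_1(p)$ with $\mathsf d(z^+,z^-)=\frac12+O(\vartheta)$ such that, for all $u\in B_1(p)$,*
$$\mathrm{St}(u):=\mathsf d^2(u,z^+)+\mathsf d^2(u,z^-)-2\mathsf d^2(u,z)-\tfrac12\mathsf d^2(z^+,z^-)=O(\vartheta).$$

*Proof.* Take a correspondence of distortion less than $2\vartheta$. A point corresponding to $p$ is within $1+2\vartheta$ of $(s,x')$ for all $|s|<1$. It is therefore within $O(\sqrt\vartheta)$ of the centre.

So if $(t,y)$ corresponds to $z$, the points $(t\pm\frac14,y)$ lie in the product ball. For this triple the expression $\mathrm{St}$ vanishes identically in the product. Choose $z^\pm$ corresponding to $(t\pm\frac14,y)$. ∎

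**Weighted manifolds.** Let $\Omega$ be a complete, locally convex region in a Riemannian $n$-manifold, with its intrinsic distance. Let $\psi$ be smooth and positive in its interior, and suppose that
$$\mathsf R:=\operatorname{Ric}-k\,\psi^{-1}\operatorname{Hess}\psi\ge0 .$$
Then $(\Omega,\psi^k\mathrm{vol})$ is $\mathsf{RCD}(0,n+k)$. This is the usual Bakry–Émery criterion [S]. It applies because minimizing geodesics between interior points stay in the interior.

Consider $g=\alpha^2dt^2+\beta^2dy^2+\gamma^2dx^2$, with coefficients depending on $(t,y)$, and $\psi=\psi(y)$. Put $K:=-[(\beta_t/\alpha)_t+(\alpha_y/\beta)_y]/(\alpha\beta)$. In the orthonormal coordinate frame, the warped product formulas give the following nonzero components:
$$
\begin{aligned}
\mathsf R_{tt}&=-\frac{(\beta_t/\alpha)_t}{\alpha\beta}-\frac{(\gamma_t/\alpha)_t}{\alpha\gamma}-\frac{(\gamma\psi^k\alpha_y/\beta)_y}{\alpha\beta\gamma\psi^k},\\
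\mathsf R_{ty}&=\frac1{\alpha\beta}\Big[\frac{k\beta_t\psi_y}{\beta\psi}-\frac{\gamma_{ty}-\alpha_y\gamma_t/\alpha-\beta_t\gamma_y/\beta}\gamma\Big],\\
\mathsf R_{yy}&=K-\frac{k(\psi_y/\beta)_y}{\beta\psi}-\frac{(\gamma_y/\beta)_y}{\beta\gamma}-\frac{\beta_t\gamma_t}{\alpha^2\beta\gamma},\\
\mathsf R_{xx}&=-\frac{(\beta\gamma_t/\alpha)_t}{\alpha\beta\gamma}-\frac{(\alpha\psi^k\gamma_y/\beta)_y}{\alpha\beta\gamma\psi^k}.
\end{aligned}
$$
For a surface, omit $x$ and put $\gamma=1$.

Fix smooth functions $\chi,\chi_1:\mathbb R\to[0,1]$. We require $\chi=1$ on $[-\frac1{10},\frac1{10}]$ and $\operatorname{supp}\chi\subset(-\frac15,\frac15)$. We also require $\chi_1=1$ on $[-1,1]$ and $\operatorname{supp}\chi_1\subset(-2,2)$.

Below, $\rho>0$ is a small parameter, chosen after all constants, and $Y:=y/\rho$.

### 6.2 Result

Theorem 1.2 follows from the next two propositions.

**Proposition 6.2 (A defect near a line).** *Theorem 1.2 holds for $N\ge4$.*

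*Proof.* **The metric.** Put $k:=N-2$, $c:=\rho^2$ and
$$G(Y):=Y+\operatorname{arsinh}Y+c(1-2c)\tanh(Y/c^2).$$
This function is odd, it is increasing and concave on $[0,\infty)$, and $cG'(0)=1$. For $Y\ge\frac12$ we have $G\approx Y$, $G'\approx1$ and $-G''/G\gtrsim Y^{-3}$, uniformly in $\rho$.

Let $\sigma\ge0$ be smooth, supported in $(\frac12,3)$ and equal to $1$ on $[1,2]$. Define
$$U(Y):=\int_Y^\infty G(s)^{-k}\int_0^sG^k\sigma\;ds.$$
Then $U$ is constant on $[0,\frac12]$, $\ 0\le U\lesssim(1+Y)^{1-k}$, and $|U''|\lesssim(1+Y)^{-3}$.

Let $B\ge0$ be a fixed nonzero smooth function, supported in $(1,2)$ and small in $C^1$. On the half-plane $\{y\ge0\}$ take
$$\alpha=1+M\rho^2\chi_1(t)U(Y),\qquad\beta=1+\chi(t)B(Y),\qquad\psi=\rho G(Y),$$
with $M$ a large constant.

**Curvature.** The last term of $\mathsf R_{tt}$ equals $M\chi_1(\sigma+U'\beta_Y/\beta)/(\alpha\beta^2)$. It is nonnegative, and it is $\gtrsim M$ on $T:=\operatorname{supp}\chi\times\{1\le Y\le2\}$.

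The first term of $\mathsf R_{tt}$ is $O(1)$, and $\mathsf R_{ty}=O(1/\rho)$. Both vanish outside $T$.

For $Y\ge\frac12$ we have $K=O(MY^{-3})$ and $-(\psi_y/\beta)_y/(\beta\psi)\gtrsim\rho^{-2}Y^{-3}$. Hence $\mathsf R_{yy}\gtrsim\rho^{-2}Y^{-3}$ there. For $Y\le\frac12$ we have $K=0$ and $\mathsf R_{yy}\ge0$.

Thus $\mathsf R\ge0$ for $M$ large and $\rho$ small. The boundary is a geodesic, so the weighted half-plane is $\mathsf{RCD}(0,N)$.

**The long geodesic.** Put $q_\pm:=(\pm L,\frac14)$, with $L:=c_1\rho^{1-N}$. The coordinate segment between these points has length at most $2L+C\rho^{N-1}$. Moreover $g\ge dt^2+dy^2$.

So a minimizing geodesic between them meets $\{t=0\}$ at a point $p=(0,y_1)$ with $(y_1-\frac14)^2\lesssim c_1$. For $c_1$ small, $z:=(0,0)$ lies in $B_{1/2}(p)$. The excess at $p$ is zero, and $\mathsf d(p,q_\pm)\ge L$.

**The obstruction.** Suppose that Lemma 6.1 applies with $\vartheta\le\rho$, and write $z^\pm=(t^\pm,y^\pm)$. On bounded sets, $\mathsf d$ is the Euclidean distance up to $O(\rho)$.

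In the Euclidean plane $\mathrm{St}(u)=2|u-\bar z|^2-2|u-z|^2$, where $\bar z$ is the midpoint of $z^\pm$. Hence $\bar z=z+O(\rho)$. As $y^\pm\ge0$, we get $z^\pm=(\pm\frac14,0)+O(\rho)$, after relabelling.

Take $u:=(0,\frac14)$. The coordinate segments from $u$ to $z^\pm$ avoid $T$, so
$$\mathsf d^2(u,z^\pm)\le(t^\pm)^2+\tfrac1{16}+O(\rho^2).$$
A geodesic from $z$ to $u$ stays in $|t|=O(\sqrt\rho)$, where $\chi=1$. Hence $\mathsf d(u,z)\ge\frac14+\rho\int B$. Finally, $\mathsf d(z^+,z^-)\ge t^+-t^-$. Altogether
$$\mathrm{St}(u)\le-\rho\int B+O(\rho^2).$$
Therefore $\vartheta\gtrsim\rho\approx L^{-1/(N-1)}$.

**The smooth example.** For integer $N$, put $\phi:=c\psi$ and consider $g+\phi^2g_{S^k}$. The function $\phi$ is odd with $\phi'(0)=1$. Near $y=0$ we have $\beta=1$, and $\alpha$ does not depend on $y$. So this is a complete smooth metric on $\mathbb R^N$.

Its Ricci tensor on the base is $\mathsf R$. On the fibres it is
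$$(k-1)\frac{1-|\nabla\phi|^2}{\phi^2}-\frac{\Delta\phi}\phi .$$
This is nonnegative, because $|\nabla\phi|\le1$, $\ \alpha_y\le0$ and $(\phi_y/\beta)_y\le0$.

The base embeds isometrically, and over bounded sets the fibres have diameter $O(\rho^2)$. So both the long geodesic and the lower bound persist. ∎

**Proposition 6.3 (A defect near a strip).** *Theorem 1.2 holds for $3<N<4$.*

*Proof.* **The metric.** Put $k:=N-3\in(0,1)$ and $\lambda:=\rho^{N+2}$. Choose a smooth $B$ on $[0,\infty)$, equal to $1$ on $[0,1]$ and supported in $[0,2)$, with $\int Y^kB\,dY=0$. Put $A:=YB'/k$. Since $Y^k(A+B)=Y(Y^kB)'/k$ has integral zero, the equation
$$W''+kW'/Y=-(A+B)$$
has a solution $W$ which is smooth and even at $0$ and vanishes for $Y\ge2$.

Let $\sigma\ge0$ be smooth, equal to $1$ on $[0,2]$ and supported in $[0,3)$. Define $U(y)$ on $[0,\frac12]$ by
$$(\cos y\,\sin^ky\;U')'=-\rho^4\sigma(Y)\cos y\,\sin^ky,\qquad U'(0)=0,\quad U(\tfrac12)=0.$$
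Then $|U|\lesssim\lambda$, $\ |U'|\lesssim\min\{\rho^4y,\lambda y^{-k}\}$ and $|U''|\lesssim\rho^4$. With constants $\iota$ small and $M$ large, take $\psi=\sin y$ and
$$
\begin{gathered}
\alpha=1+\iota\rho^4\chi''(t)W(Y)+M\chi_1(t)U(y),\\
\beta=1+\iota\rho^2\chi(t)A(Y),\qquad\gamma=\cos y+\iota\rho^2\chi(t)B(Y).
\end{gathered}
$$

**Curvature.** Both $\mathsf R_{xx}$ and $\mathsf R_{yy}$ equal $1+k+O(\iota)+o(1)$ as $\rho\to0$. Outside $T:=\operatorname{supp}\chi\times\{Y\le2\}$ we have $\mathsf R_{ty}=0$ and $\mathsf R_{tt}=M\chi_1\rho^4\sigma/\alpha\ge0$. On $T$,
$$
\begin{aligned}
\mathsf R_{tt}&=-\iota\rho^2\chi''\,(A+B+W''+kW'/Y)+M\rho^4+O(\rho^4),\\
\mathsf R_{ty}&=\iota\rho\chi'\,(kA/Y-B')+O(\rho^3).
\end{aligned}
$$
For small $\rho$ the implicit constants do not depend on $M$. Both brackets vanish by construction. So $\mathsf R\ge0$ for $M$ large.

**The domain and the long geodesic.** With $M'\gg M$, let
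$$\Omega:=\big\{|x|\le\tfrac1{10},\ \ 0\le y\le\tfrac12,\ \ \Xi\ge\cos\tfrac14\big\},\qquad\Xi:=\cos x\cos y-M'\lambda\sqrt{1+t^2}.$$
The faces $\{y=0\}$ and $\{x=\pm\frac1{10}\}$ are totally geodesic, by symmetry.

Where $|t|\ge2$, the metric is that of $\mathbb R\times S^2$, and $\Xi$ is concave. Where $|t|\le2$, the face $\{\Xi=\cos\frac14\}$ lies in $\{y\ge\frac15\}$. There $g=\alpha^2dt^2+g_{S^2}$, with $\alpha-1=O(M\lambda)$ in $C^1$. Hence, for some $c_2>0$,
$$\operatorname{Hess}\Xi\le-c_2\,g_{S^2}-(c_2M'-CM)\lambda\,dt^2+O(MM'\lambda^2)\le0.$$
So $\Omega$ is locally convex, and the weighted space is $\mathsf{RCD}(0,N)$.

In coordinates $(t,x,y)$, the points $q_\pm:=(\pm2L,0,0)$ lie in $\Omega$ for $L:=c_1/\lambda$ with $c_1$ small. Let $p$ be a point with $t=0$ on a minimizing geodesic between them. Then $\mathsf d(p,q_\pm)\ge L$, and $z:=(0,-\frac1{10},0)$ lies in $B_{1/2}(p)$.

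**Position of $z^\pm$.** Suppose that Lemma 6.1 applies with $\vartheta\le\rho^2$. On bounded sets, $\mathsf d$ agrees up to $O(\rho^2)$ with the distance of $\mathbb R\times Q$. Here $Q$ is a convex spherical region with a right-angled corner at $v=(-\frac1{10},0)$.

Write $z^\pm=(t^\pm,v^\pm)$ and $v^\pm=(x^\pm,y^\pm)$. We use $\mathrm{St}(u)=O(\rho^2)$ three times.

- Varying the $t$-coordinate of $u$ gives $t^++t^-=O(\rho^2)$.
- The right angle and nonnegative curvature give $\mathsf d_Q^2(v^+,v^-)\le\mathsf d_Q^2(v,v^+)+\mathsf d_Q^2(v,v^-)$. So the choice $u=z$ yields $\mathsf d_Q(v,v^\pm)=O(\rho)$.
- For $u=(0,-\frac1{10},\frac1{10})$, Taylor's formula gives $\mathrm{St}(u)=-(y^++y^-)/5+O(\rho^2)$. Hence $y^\pm=O(\rho^2)$.

After relabelling, we also have $t^\pm=\pm\frac14+O(\rho^2)$.

**The obstruction.** Take $u:=(0,\frac1{10},0)$. Along the coordinate segment from $u$ to $z^\pm$ we have $B=1$, and the mean of $\chi$ is at most $9/10$. Therefore
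$$\mathsf d^2(u,z^\pm)\le(t^\pm)^2+\tfrac1{25}\big(1+\tfrac95\iota\rho^2\big)+O(\rho^4).$$

Now parametrize a geodesic from $z$ to $u$ on $[0,1]$. Its speed is $d=\frac15+O(\rho^2)$, and it stays in the region where $\chi=1$. There $\gamma\ge1+\iota\rho^2-y^2$, provided $\iota$ is small. Along the geodesic,
$$\gamma|\dot x|\le d-\frac{\dot y^2}{4d},\qquad|\dot x|\le2d,\qquad\max y^2\le\frac14\int_0^1\dot y^2 .$$
Integrating, we find
$$\frac{1+\iota\rho^2}5\le d-\Big(\frac1{4d}-\frac d2\Big)\int_0^1\dot y^2\le d .$$
Finally, $\mathsf d(z^+,z^-)\ge t^+-t^--O(\rho^4)$. These estimates give
$$\mathrm{St}(u)\le-\tfrac2{125}\,\iota\rho^2+O(\rho^4).$$
Thus $\vartheta\gtrsim\rho^2\approx L^{-2/(N+2)}$. ∎
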